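\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem*{Def}{Definition}
\theoremstyle{definition}
\newtheorem*{Ex}{Example}
\newtheorem*{Rem}{Remark}
\newtheorem*{Rems}{Remarks}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

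\begin{document}

\title[Orientifold DT invariants of K3 surfaces]{Orientifold Donaldson-Thomas invariants of K3 surfaces and $S$-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, in every rank, the orientifold Donaldson-Thomas invariants that count orthogonal and symplectic instantons on a K3 surface. Up to eta factors, their generating series are explicit algebraic expressions in Weber's modular functions. It follows that the associated Vafa-Witten partition functions satisfy $S$-duality: inversion of the coupling exchanges $Sp(2n)$ with $O(2n+1)$ and preserves $O(2n)$. The trace of the duality on BPS cohomology gives the product of the orthogonal and symplectic series. We separate the two factors by proving an equivariant Salamon identity for singular symplectic varieties, whose local terms are evaluated on self-dual quivers with potential.
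\end{abstract}

\maketitle

\section*{Introduction}

Vafa and Witten \cite{VW} predicted that Euler characteristics of moduli spaces of $G$-instantons on a four-manifold are the coefficients of a modular form, and that inverting the modular parameter replaces $G$ by its Langlands dual. Their first test of this $S$-duality was a K3 surface with $G=SU(2)$. For groups of type $A$ the K3 case is now understood in every rank \cite{TT}, \cite{MT}, \cite{JK}, \cite{JT}, ultimately because smooth moduli spaces of sheaves on a K3 surface are deformations of Hilbert schemes of points. In type $A$, however, a group and its dual share a Lie algebra. The pair $Sp(2n)$, $SO(2n+1)$ is a sharper test; see \cite{Wu}. Its moduli spaces are singular and have no known description by Hilbert schemes. We know of no earlier formula for their partition functions on a K3 surface when $n\geq 2$.

Orientifold Donaldson-Thomas (DT) theory supplies invariants for such singular spaces. It was introduced by Young \cite{Y1}, who proposed that BPS states of an orientifold are counted by stacks of self-dual objects in a category with duality, and computed these counts for quivers. Integrality results were proved in \cite{Y2}, \cite{BDIKP}, \cite{HK}. Bu \cite{Bu} extended the definition to three dimensional Calabi-Yau categories, including Higgs complexes on K3 surfaces. The purpose of this paper is to solve the numerical theory of $X\times\C$, where $X$ is a projective K3 surface and the duality is $E\mapsto E^{\vee}$.

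There are two series, $\DT^+$ for orthogonal objects and $\DT^-$ for symplectic objects. An object of rank $r$ with $c_2=r+s$ has weight $p^rq^s$. The square roots $Z^{\pm}=(\DT^{\pm})^{1/2}$ count an object with finite isometry group with the inverse of the order of that group, so they are the Vafa-Witten series. Put $h(q)=q\prod_{n\geq1}(1+q^n)^{24}$ and
\begin{equation}\label{eq:ei}
\begin{gathered}
e_1=\frac{1}{16h(q)},\qquad e_2=\frac{1}{16h(-q)},\qquad e_3=256h(q^2),\qquad c=256h(p^2),\\
W_i=(1-c/e_i)^{1/2},\qquad \Pi=W_1W_2W_3,\qquad \cN=(p^4)_\infty^{-3}(q^2)_\infty^{-3}\,\Pi^{-1/4},\\
P_0=W_1+W_2+W_3+\Pi,\qquad P_i=W_j+W_k-W_i-\Pi,
\end{gathered}
\end{equation}
where $\{i,j,k\}=\{1,2,3\}$. Our main result, Theorem \ref{thm:main}, is that
\[
Z^+=\frac{\cN}{2}\left(\sqrt{P_0}+\sqrt{P_3}\right),\qquad\qquad Z^-=\frac{\cN}{64\,p\,q^{1/2}}\sqrt{P_1}.
\]
When $q=e^{\pi i\tau}$, the transformation $\tau\mapsto-1/\tau$ exchanges $e_1$ and $e_3$. It therefore fixes $P_0$ and exchanges $P_1$ and $P_3$. This is $S$-duality for all the orthogonal and symplectic groups at once (Theorem \ref{thm:S}).

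To explain the proof, pretend that the moduli space $M$ of all objects with a given Mukai vector is smooth. Duality is a symplectic involution $\sigma$ of $M$ with fixed locus $M^+\sqcup M^-$, the orthogonal and the symplectic objects. The trace of $\sigma$ on cohomology can be computed, but it gives only the sum $\chi(M^+)+\chi(M^-)$. Now expand the holomorphic Lefschetz formula at $y=e^z$ to second order:
\[
y^{-\frac12\dim M}\chi_y(M;\sigma)=\sum_{\pm}\chi(M^{\pm})\Big(1+z^2\Big(\frac{\dim M^{\pm}}{24}+\frac{\operatorname{codim}M^{\pm}}{8}\Big)\Big)+O(z^3).
\]
For $\sigma=1$ this is the identity of Libgober-Wood and Salamon \cite{LW}, \cite{Sa}. Since $M^+$ and $M^-$ have different dimensions, it determines both Euler characteristics.

In reality $M$ is almost never smooth. Theorem \ref{thm:salamon} extends the identity to Hodge modules on singular symplectic varieties. Its local terms live on the self-dual quivers with potential of \cite{Y1}, and we evaluate them in Theorem \ref{thm:local}. The trace of the duality on BPS cohomology is found in Proposition \ref{prop:trace}. Together these give two bilinear equations for $Z^{\pm}$ (Theorem \ref{thm:bilinear}), which we solve using a denominator formula of Borcherds.

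We rely on two recent theorems, both stated below in the form in which they are used. One is the BPS decomposition of Hennecart and Kinjo \cite{HK}. The other is the description of the BPS cohomology of one dimensional sheaves by Davison, Hennecart, Kinjo, Schiffmann and Vasserot \cite{DHKSV}. Two ideas come from physics. Non-simply laced gauge theories arise by twisting with an outer automorphism \cite{Va}, and gauge theory indices split into holonomy saddles \cite{HLY}.

\subsection*{Notation}
We work over $\C$. Write $(q)_\infty=\prod_{n\geq1}(1-q^n)$ and $\eta(q)=q^{1/24}(q)_\infty$. The series $j(q)=q^{-1}+744+\cdots$ and $E_2(q)=1-24q-\cdots$ are the usual ones. Generating series lie in $\Q[\![p/q,q]\!]$, up to monomial factors, and roots have positive leading coefficient. We always put $y=e^z$. The integral of a constructible function against the Euler characteristic is $\int(-)\,d\chi$.

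\section{Self-dual objects on a K3 surface}\label{sec:prelim}

This section introduces the moduli stacks, their local models and their invariants.

\subsection{Moduli stacks}

Let $X$ be a projective K3 surface and $\omega$ a real ample class orthogonal to no non-zero element of $NS(X)$. Let $\mathcal{A}\subset D^b(X)$ be the extension closure of the $\mu_\omega$-stable vector bundles with $c_1=0$ and the objects $\cO_x[-1]$, $x\in X$. It is the category of semistable objects of one phase for a Bridgeland stability condition \cite{Br}, and the listed objects are its simple objects. An object of rank $r$ with $c_2=r+s$ has Mukai vector $(r,0,-s)$. We write $v=(r,s)$, so that $v^2=2rs$, and put $x^v=p^rq^s$.

The stack $\MM_v$ of objects of class $v$ is $0$-shifted symplectic of virtual dimension $v^2$. It has a proper good moduli space $M_v$ \cite{AHH}, whose points are those of the Uhlenbeck compactification \cite{Ta}. Direct sum makes $M=\bigsqcup_vM_v$ a monoid.

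The functor $S=R\mathcal{H}om(-,\cO_X)$ preserves $\mathcal{A}$ and induces an involution $\sigma$ of $\MM_v$ and $M_v$. An \emph{orthogonal} or \emph{symplectic} object is an object $E$ with a symmetric or skew-symmetric isomorphism $E\simeq S(E)$. These form $0$-shifted symplectic stacks $\MM^+_v$ and $\MM^-_v$. Their virtual dimensions are $-\chi(\Lambda^2E)$ and $-\chi(\Sym^2E)$, that is,
\begin{equation}\label{eq:vd}
\mathrm{vd}^{\pm}(v)=\tfrac12v^2\mp\ell(v),\qquad \ell(v)=r+2s.
\end{equation}
A symplectic object has even $r$. An orthogonal object has even $r+s$, because Serre duality makes $H^1(E)$ symplectic and $H^0(E)$ dual to $H^2(E)$. In particular all virtual dimensions are even.

\subsection{Self-dual quivers as local models}

Fix a finite set $\{E_i\}_{i\in Q_0}$ of pairwise non-isomorphic simple objects which is preserved by $S$. Its Ext quiver has a contravariant involution $\sigma$. For a dimension vector $d$ let $E_d=\bigoplus_iE_i^{\oplus d_i}$, of class $v(d)$, and put
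\[
G_d=\operatorname{Aut}(E_d),\qquad\g_d=\Hom(E_d,E_d),\qquad V_d=\Ext^1(E_d,E_d).
\]
Write $H(d)=d+\sigma(d)$. The representation $V_d$ is symplectic, with moment map $\mu$.

Suppose that $\sigma(d)=d$. The stabilizer of $E_d$ in $[\MM_v/\Z_2]$ is $\tilde G_d=G_d\sqcup G_d^\sigma$, where $G_d^\sigma$ is the set of isomorphisms $E_d\simeq S(E_d)$. It acts symplectically on $V_d$. An element $g\in G^\sigma_d$ is an orthogonal structure if $g^2=1$ and a symplectic structure if $g^2=-1$. A solution of $g^2=\pm1$, if there is one, is unique up to conjugation. We denote its fixed points by $G_d^{\pm}\subset G_d$, $\g_d^{\pm}\subset\g_d$ and $V_d^{\pm}\subset V_d$. Thus $V^{\pm}_d$ is a space of self-dual representations of the Ext quiver.

\begin{Lem}\label{lem:model}
Let $\sigma(d)=d$ and $v=v(d)$.
\begin{enumerate}
\item Near $E_d$, and \'etale locally over the good moduli spaces, $[\MM_v/\Z_2]$ is isomorphic to $[\mu^{-1}(0)/\tilde G_d]$ and $\MM^{\pm}_v$ is isomorphic to the Hamiltonian reduction of $V^{\pm}_d$ by $G^{\pm}_d$.
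\item The space $M_v$ has a $\sigma$-invariant Poisson bracket whose symplectic leaves are the components of the strata by Jordan-H\"older type. Under dilation of the cone $\mu^{-1}(0)\git G_d$, the rescaled bracket converges to the standard bracket of the cone.
\end{enumerate}
\end{Lem}

\begin{proof}
By the slice theorem \cite{AHR}, $[\MM_v/\Z_2]$ is formally the quotient of the zero locus of a $\tilde G_d$-equivariant map $V_d\to\g_d^\vee$ with quadratic term $\mu$. Since $R\Hom(E_d,E_d)$ is formal \cite{Da}, this map is carried to $\mu$ by a $G_d$-equivariant formal change of coordinates and equations which is tangent to the identity. Such changes form a torsor under a pro-unipotent group, so $\tilde G_d/G_d=\Z_2$ fixes one of them. Equivariant Artin approximation and Luna's fundamental lemma \cite{AHR} give the first isomorphism. The second follows, as $\MM^{\pm}_v$ is the stack of pairs $(E,g)$ with $g^2=\pm1$.

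Serre duality turns the differential of a local function on $M_v$ into a vector field on $\MM_v$. This defines the bracket. Vector fields on the stack preserve the type of the stabilizer, so they are tangent to the strata. The tangent space to the stratum at $E_d$ is $V_d^{G_d}$, on which the pairing is non-degenerate. In the chart of (1) the bracket comes from an invariant bivector field along $\mu^{-1}(0)$ whose value at the origin is inverse to the symplectic form of $V_d$. Rescaling makes this field constant in the limit.
\end{proof}

\subsection{Hodge modules and the BPS decomposition}\label{sec:bps}

For an equivariant complex $\cF$ of mixed Hodge modules, let $\DR_y(\cF)$ be the class of its graded de Rham complex in equivariant coherent $K$-theory \cite{CMSS}, \cite{DMu}. It is normalized so that the constant sheaf on a smooth variety gives $\sum_k(-y)^k[\Omega^k]$. It commutes with proper direct images and with external and symmetric products. For a symmetry $g$, let $\chi_y(\cF;g)$ be the trace of $g$ on the derived sections of $\DR_y(\cF)$. On a projective variety this is $\sum(-1)^iy^k\Tr(g\,|\operatorname{gr}_F^kH^i(\cF))$.

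On an affine cone we include the character of a contracting torus, so that $\chi_y(\cF;g)$ is a Laurent polynomial in $y$ whose coefficients are rational functions on the torus. De Rham cohomology has weight zero and equals the stalk at the vertex, so
\begin{equation}\label{eq:stalk}
\chi_y(\cF;g)|_{y=1}=\Tr(g\,|\,\cF_0).
\end{equation}
We use logarithmic coordinates on the torus. The \emph{term of degree $k$} of such a function is the coefficient of $\epsilon^k$ after $z$ and these coordinates are multiplied by $\epsilon$.

Consider the smooth stacks $\NN_d=[(V_d\times\g_d)/G_d]$ and $\NN_d^{\pm}=[(V^{\pm}_d\times\g^{\pm}_d)/G^{\pm}_d]$, with potential $f(a,\xi)=\langle\mu(a),\xi\rangle$. Let $\cI_d$ be the intersection complex, of weight zero, of $(V_d\times\g_d/\C)\git G_d$ if a general closed orbit has finite stabilizer in $G_d/\C^\times$, and zero otherwise. Define $\cI^{\pm}_d$ in the same way on $(V^{\pm}_d\times\g^{\pm}_d)\git G^{\pm}_d$, without removing scalars. The \emph{BPS sheaves} are the vanishing cycles $\cB_d=\varphi_f\cI_d$ and $\cB^{\pm}_d=\varphi_f\cI^{\pm}_d$. They are supported on $\{\xi=0\}$, and they are the local models of pure Hodge modules $\cB_v$ and $\cB_v^{\pm}$ on the good moduli spaces of $\MM_v$ and $\MM^{\pm}_v$ \cite[\S7.2]{BDIKP}.

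Let $\pi$ denote the map to a good moduli space, and $\Q^{\mathrm{vir}}$ the constant sheaf shifted and twisted by the virtual dimension to have weight zero. The BPS decomposition \cite{DM}, \cite[Theorem 1.3, Remark 1.4 and \S5]{HK} gives torus equivariant isomorphisms
\begin{align}
\bigoplus_d\pi_*\Q^{\mathrm{vir}}_{\NN_d}&\simeq\Sym\Big(\bigoplus_{d\neq0}\cI_d\boxtimes\Q_{\C}\otimes H^*(B\C^\times)\Big),\label{eq:pbw}\\
\bigoplus_d\pi_*\Q^{\mathrm{vir}}_{\NN^{\pm}_d}&\simeq\bigoplus_{m\geq0}\Big(\bigoplus_{d^\bullet,e}\cI^{\pm}_{d^\bullet;e}\boxtimes\Q_{\C^m}\otimes H^*(B\C^\times)^{\otimes m}\otimes\sgn\Big)^{\Z_2\wr S_m}.\label{eq:sdpbw}
\end{align}
Here $\cI^{\pm}_{d^\bullet;e}=\cI_{d^1}\boxtimes\cdots\boxtimes\cI_{d^m}\boxtimes\cI^{\pm}_e$ is pushed forward by direct sum to dimension vector $\sum_jH(d^j)+e$. The sign of a signed permutation is the parity of the number of positive weights of the tangent complex which it makes negative. The same isomorphisms hold for $\pi_!\Q^{\mathrm{vir}}$ on $\MM_v$, on $\MM^{\pm}_v$ and on their local models, with $\cB$ in place of $\cI$ and $H_c^*(\C\times B\C^\times)$ in place of $\Q_\C\otimes H^*(B\C^\times)$.

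By averaging, the class of \eqref{eq:sdpbw} is a sum of traces over the tuples $(d^\bullet;e)$ and the signed permutations $w$ fixing them, with weights $\sgn(w)/(2^mm!)$. Write $\sum'$ for this weighted sum restricted to those $w$ all of whose cycles are negative, that is, to $\det(1-w)\neq0$.

\begin{Lem}\label{lem:divide}
The class of \eqref{eq:sdpbw} is the product of the sum $\sum'$ and the square root of the class of \eqref{eq:pbw}, pushed forward by $E\mapsto E\oplus S(E)$. The same is true with $\cB$ in place of $\cI$.
\end{Lem}

\begin{proof}
Order the blocks $d^j$ cycle by cycle. Then the trace and the sign of $w$ are products of a factor for the positive cycles and a factor for the negative cycles together with $e$. A positive cycle is conjugate to an ordinary permutation. It has sign $+1$, because transposing two equal blocks $d$ reverses $v(d)^2$ weights, an even number. A $k$-cycle has $2^{k-1}$ positive lifts among its $2^k$ lifts. The exponential formula now shows that the positive cycles contribute the square root of the symmetric algebra.
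\end{proof}

\subsection{Orientifold DT series}

Let $\chi_y$ of a stack be defined by its compactly supported cohomology, so that $\chi_y(\C)=y$. Put
\[
A=\sum_vy^{-v^2/2}\chi_y(\MM_v)x^v,\qquad A^{\pm}=\sum_vy^{-\mathrm{vd}^{\pm}(v)/2}\chi_y(\MM^{\pm}_v)x^v.
\]
Because $f$ is linear in $\xi$, the difference $[f=0]-[f=1]$ used in \cite[\S3.5]{Y1} equals $[\g]\cdot[\mu=0]$. Hence $A^{\pm}$ is Young's orientifold DT series for $X\times\C$, with the $\chi_y$-genus in place of the point count. Numerical invariants are extracted as in \cite{Bu}, by removing the hyperbolic contributions.

\begin{Def}
The numerical orientifold DT series and the Vafa-Witten series are
\[
\DT^{\pm}=\lim_{y\to1}\frac{A^{\pm}(p,q)}{A(p^2,q^2)^{1/2}},\qquad\qquad Z^{\pm}=(\DT^{\pm})^{1/2}.
\]
\end{Def}

\begin{Prop}\label{prop:nu}
The limit exists. Its coefficient of $x^v$ is $\int_{M_v^\sigma}\nu^{\pm}d\chi$, where
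\begin{equation}\label{eq:nu}
\nu^{\pm}(E_d)=\sideset{}{'}\sum_{\sum H(d^j)+e=d}\frac{\Tr(w\,|\,(\cB^{\pm}_{d^\bullet;e})_0)}{\det(1-w)}.
\end{equation}
\end{Prop}

\begin{proof}
By Lemma \ref{lem:divide} the coefficient of the quotient is $\sum'\chi_y(\cB^{\pm}_{v^\bullet;e};w)\,y^m/\det(y-w)$. This is regular at $y=1$. There the trace of $w$ on cohomology is the Euler integral over $M_v$ of its traces on stalks.
\end{proof}

\section{A Salamon identity for singular symplectic varieties}

We show here that, to second order in $z$, an equivariant $\chi_y$-genus is the Euler integral of a local quantity.

Let $M$ be a projective variety with an involution $\sigma$ and a $\sigma$-invariant Poisson bracket $\varpi$ having finitely many algebraic symplectic leaves. Suppose that at each $x\in M^\sigma$ the analytic germ of $(M,\sigma)$ is identified with the germ at the vertex of an affine cone $C_x$ with involution. Suppose also that the leaves of the germ extend to dilation invariant strata of $C_x$, and that the rescalings of $\varpi$ converge to a homogeneous bracket $\varpi_0$ with these strata as leaves. Normalize the coordinate $t$ on the contracting torus so that $\varpi_0$ has weight $e^{-t}$.

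\begin{Def}
A $\sigma$-equivariant complex $\cF$ of mixed Hodge modules on $M$ is admissible if
\begin{enumerate}
\item on each leaf, the weight graded pieces of its cohomology sheaves become constant on a finite \'etale cover, and
\item its germ at each $x\in M^\sigma$ is the germ of a dilation equivariant complex $\cF^x$ on $C_x$.
\end{enumerate}
\end{Def}

\begin{Thm}\label{thm:salamon}
Let $\cF$ be admissible. Suppose that for each $x\in M^\sigma$ the term of degree two of $\chi_y(\cF^x;\sigma)$ is $z(z+t)\,\psi_x(z/t)$ for a polynomial $\psi_x$. Then the coefficient of $z^2$ in $\chi_y(\cF;\sigma)$ is $\int_{M^\sigma}\psi_x(0)\,d\chi$.
\end{Thm}

\begin{proof}
We prove a more general statement. For every admissible $\cF$ the term of degree two has the form $z\,k_x(z,t)$, and the coefficient of $z^2$ is the Euler integral of
\begin{equation}\label{eq:functional}
x\mapsto\frac{k_x(0,t)-k_x(-t,t)}{t}.
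\end{equation}

\emph{Step 1: reduction to smooth varieties.} The statement is additive in $\cF$, and leaves exchanged by $\sigma$ contribute nothing. So let $\cF$ be the extension by zero of a pure variation on a $\sigma$-stable leaf $L$. Choose a finite \'etale cover $L'\to L$, Galois over $[L/\Z_2]$, on which it becomes a constant Hodge structure. The trace of $\sigma$ is the average, over its lifts $g$ to $L'$, of the trace on this Hodge structure times the trace for the extension by zero of $\Q_{L'}$.

Normalize $\overline L$ in $L'$ and take the canonical log resolution. Resolve the extension by zero by the constant sheaves on intersections of boundary divisors. Local Hamiltonian flows on $M$ preserve $L$ and lift to $L'$. They therefore lift to the normalization and to the canonical resolution, where they preserve the boundary divisors. These constructions commute with passing to the cones, on which dilations lift after a finite cover of the torus.

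It is thus enough to treat a Laurent polynomial in $y$ times $\chi_y(\Q_Y;g)$. Here $Y$ is smooth and projective, $\rho:Y\to M$ is a morphism to which Hamiltonian vector fields lift, and $g$ is a lift of $\sigma$ of finite order.

\emph{Step 2: Riemann-Roch.} Let $F$ be a component of $Y^g$ of dimension $n$, and put $e(z)=\sum_jc_{n-j}(T^*F)z^j$. We absorb the sign $(-1)^n$ into $\int_F$, so that $\int_Fe(0)=\chi(F)$. In the holomorphic Lefschetz formula the integrand is $e(z)$ times a power series in $z$ and Chern classes which is constant when $z=0$. So the contribution of $F$ is
\[
\int_Fe(z)\big(a_0+a_1z+z(a_2z+\kappa)+\text{terms of degree}\geq3\big)
\]
with $a_i\in\C$ and $\kappa\in H^2(F)$. Its coefficient of $z^2$ is
\begin{equation}\label{eq:global}
a_2\chi(F)+\int_F\kappa\,c_{n-1}(T^*F).
\end{equation}
The same formula holds equivariantly for the corresponding variety $F^x$ over $C_x$. Its contribution to $k_x$ is $\int_{F^x}(a_2z+\kappa)e(z)$.

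\emph{Step 3: a Lagrangian cycle.} Embed $M$ equivariantly in a projective space, with fixed locus $B$. Identify $T^*B$ with the invariant covectors. The kernel $\Lambda$ of $\varpi$ on $T^*B|_{M^\sigma}$ is the union of the conormal bundles of the manifolds $L^\sigma$, since these are symplectic. So $\Lambda$ is a closed conic Lagrangian subvariety.

A point $(a,\xi)\in F\times_BT^*B$ gives a covector $\rho^*\xi$ at $a$, and also a vector at $a$, the lift of $\varpi(\xi)$. They annihilate each other because $\varpi$ is skew. Both are non-zero if $\xi\notin\Lambda$; for the covector, note that it pairs non-trivially with the lift of some $\varpi(\xi')$. Using a Hermitian metric we obtain a $2$-frame of $T^*F$ away from $\Lambda$. This lifts $c_{n-1}(T^*F)$ to a class supported over $\Lambda$.

Multiply this class by $\kappa$ and push it forward to $T^*B$. The result is a Borel-Moore class of top degree on $\Lambda$, and hence the characteristic cycle of a constructible function $\beta$ on $M^\sigma$. Kashiwara's index theorem \cite[\S9.5]{KS} gives
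\[
\int_F\kappa\,c_{n-1}(T^*F)=\int_{M^\sigma}\beta\,d\chi.
\]
Its local form gives $\beta(x)=\int_{F^x}\kappa\,b$. Here $b$ is the compactly supported lift of $c_{n-1}$ defined by the frame at $\xi=\partial u$, where $u$ is a real analytic function with an isolated minimum at $x$. We take $u$ on $C_x$ to be the sum of the squared absolute values of homogeneous coordinates.

\emph{Step 4: the local term.} Rescaling deforms $\varpi$ to $\varpi_0$ through brackets with the same leaves. The lifts extend to the limit, because they do so over the open stratum of the resolution. Since $u$ increases along the Euler field, which is tangent to the leaves, the frames remain defined away from the fibre over $x$. So we may use $\varpi_0$ to define $b$.

The frame is now equivariant for the circle, with weights $0$ and $t$. Hence $b$ has a compactly supported equivariant lift, whose image in ordinary equivariant cohomology is
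\[
c_{n-1}(T^*F^x-e^t)=\frac{e(0)-e(-t)}{t}.
\]
For degree reasons $\int b=0$. So $\int e(-t)=\int e(0)$, which is the Euler characteristic of the fibre of $F$ over $x$. The contribution of $F$ to \eqref{eq:functional} is therefore
\[
a_2\int_{F^x}e(-t)+\int_{F^x}\kappa\,b=a_2\,\chi(F\cap\rho^{-1}(x))+\beta(x).
\]
The Euler integral of this function is \eqref{eq:global}.
\end{proof}

\section{Self-dual quivers with potential}

We now compute the local terms of Theorem \ref{thm:salamon} for the BPS sheaf and express them through the functions $\nu^{\pm}$.

\subsection{Weyl integrals}

Give the linear functions on $V_d$ weight $e^{t/2}$ and those on $\g_d$ weight $e^{t'}$. For $z,t,t'<0$ consider
\begin{equation}\label{eq:weyl}
y^{-\frac12\dim V}\int\frac{\det(1-e^{z+t/2}g\,|\,V)\,\det(1-e^{z+t'}g\,|\,\g)}{\det(1-e^{t/2}g\,|\,V)\,\det(1-e^{t'}g\,|\,\g)\,\det(1-e^{z}g\,|\,\g)}\,dg,
\end{equation}
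with the invariant probability measure on a compact form. Integration over $G_d$ and over $G_d^\sigma$, with $V=V_d$ and $\g=\g_d$, defines $I_d$ and $I_d^\sigma$. Integration over $G_d^{\pm}$, with $V=V^{\pm}_d$ and $\g=\g^{\pm}_d$, defines $I^{\pm}_d$. Put $I^{\mathrm{hyp}}(z,t,t')=\sum_dI_d\,x^{H(d)}$.

\begin{Lem}\label{lem:weyl}
The integrals $I_d$, $I^\sigma_d$ and $I^{\pm}_d$ equal $\chi_y(\pi_*\Q^{\mathrm{vir}}_{\NN_d};1)$, $\chi_y(\pi_*\Q^{\mathrm{vir}}_{\NN_d};\sigma)$ and $\chi_y(\pi_*\Q^{\mathrm{vir}}_{\NN^{\pm}_d};1)$.
\end{Lem}

\begin{proof}
We must show that $\DR_y(\pi_*\Q)=\sum_k(-y)^k[\pi_*\Lambda^k\mathbb{L}]$ equivariantly, where $\mathbb{L}$ is the cotangent complex. This is a relative form of Teleman's degeneration theorem \cite[\S7]{Te}, and we follow his argument. Consider all quotient stacks of smooth varieties whose good moduli space is projective over the given affine quotient. Use induction on the dimension of the variety, and then on the largest dimension of a stabilizer.

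If the stabilizers have constant dimension, the stack is a gerbe, with connected reductive group $R$, over a smooth Deligne-Mumford stack which is proper over the base. Both sides then come from the local system $H^*(BR)=(\Sym\operatorname{Lie}(R)^\vee)^R$, which has finite monodromy. They agree because $\DR_y$ commutes with proper direct images.

Otherwise blow up the smooth locus of largest stabilizers \cite{Ki}, \cite{ER}. Both sides change by $y+\cdots+y^{k-1}$ times their values on the centre, $k$ being its codimension. Next use the Kirwan-Ness stratification of the blow-up. On both sides an unstable stratum of codimension $k$ contributes $y^k$ times the value on its fixed centre; for the coherent side this is the local cohomology calculation of \cite[\S7]{Te}. All these centres have smaller dimension, and the semistable locus has smaller stabilizers. Each step is equivariant, so the induction is complete.
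\end{proof}

Passing to vanishing cycles amounts to imposing the relation $z+t+t'=0$.

\begin{Lem}\label{lem:spec}
Let $\cI$ be $\cI_d$ or $\cI^{\pm}_{d^\bullet;e}$ and let $\cB=\varphi_f\cI$. Let $w$ be $\sigma$ in the first case and a signed permutation fixing the tuple in the second. Then
\[
\chi_y(\cI;w)|_{t'=-z-t}=\chi_y(\cB;w).
\]
\end{Lem}

\begin{proof}
Let $N$ be the affine quotient carrying $\cI$, let $N_0=\{\xi=0\}$ and let $P$ be the quotient stack of $N\setminus N_0$ by the scaling of $\xi$. It is proper over $N_0$. Let $\cI_P$ be the complex on $P$ whose pullback is $\cI$, and put $m=\DR_y(\cI_P)$ and $m_0=\DR_y(\cI|_{N_0})$. Linearize $L=\cO_P(1)$ so that $f$ is an invariant section. We compute in the equivariant $K$-theory of $N_0$, omitting direct images from the notation.

The variety $N\setminus N_0$ is the total space of $L^{-1}$ minus its zero section. So
\[
\DR_y(\cI)=m_0+m\Big(\frac{1-ye^{t+t'}L}{1-e^{t+t'}L}-1\Big).
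\]
At $e^{t+t'}=y^{-1}$ this becomes $m_0-m(1-y)/(1-yL^{-1})$, expanded in powers of $y^{-1}$.

Since $\cB$ is supported on $N_0$, its class is that of $\cI|_{N_0}$ minus the restriction to $N_0$ of the nearby cycles. The scaling of $\xi$ contracts $N$ to $N_0$ and acts on $f$ with weight one. So this restriction is the direct image of $\cI$ from $\{f=1\}$, which is the complement in $P$ of the divisor $D=\{f=0\}$. The complex $\cI_P$ has no vanishing cycles along $D$. The formula for non-characteristic restriction \cite{MSS} therefore gives $\DR_y(\cI_P|_D)=m(1-L^{-1})/(1-yL^{-1})$, and the exceptional restriction to $D$ is $y$ times this class. Subtracting the latter from $m$ shows that the direct image from $P\setminus D$ has class $m(1-y)/(1-yL^{-1})$, as required.
\end{proof}

\subsection{Expansion at the identity}

Put $c_1=\frac1{24}$, $c_{-1}=\frac18$ and $c_{\pm\sqrt{-1}}=\frac14$. If $g^4=1$, with eigenspaces $V_\varepsilon$ and $\g_\varepsilon$, put
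\[
c(g)=\sum_\varepsilon c_\varepsilon\big(z(z+t)\dim V_\varepsilon+2zt'\dim\g_\varepsilon\big).
\]

\begin{Lem}\label{lem:saddle}
There are rational functions $\zeta(G,V)$ of $(z,t,t')$, attached to symplectic representations of reductive groups, which are homogeneous of degree zero, are multiplicative in $(G,V)$ and have the following property. Modulo terms of degree at least three, the coefficients of $x^d$ in
\[
\frac{\sum_dI^{\pm}_dx^d}{I^{\mathrm{hyp}}(z,t,t')^{1/2}}\qquad\text{and}\qquad\frac{\sum_dI^\sigma_dx^d}{I^{\mathrm{hyp}}(2z,2t,2t')^{1/2}}
\]
are equal to $\sum_g\zeta(G^g,V^g)(1+c(g))$. In the first case $(G,V)=(G_d^{\pm},V_d^{\pm})$ and $g$ runs over the conjugacy classes in $G$ with $g^2=1$. In the second case $(G,V)=(G_d,V_d)$ and $g$ runs over the $G$-conjugacy classes in $G_d^\sigma$ with $g^4=1$.
\end{Lem}

\begin{proof}
On each component of the domain, Weyl's formula reduces \eqref{eq:weyl} to an integral over a translate $g_0T$ of a torus, with density $\det(1-g\,|\,\g/\mathfrak{t})/\#(N_G(g_0T)/T)$. An eigenvalue of $g\in g_0T$ on $V$ or $\g$ is a root of unity times a character of $T$. The non-constant eigenvalues come in pairs $w^{\pm1}$. So the integrand is a constant times a product $\prod_{j\in J}\phi_j$, where
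\[
\phi_j=\frac{(1-e^{a_j+b_j}w_j)(1-e^{a_j+b_j}w_j^{-1})}{e^{b_j}D_j}=1+\frac{k_j}{D_j},\qquad D_j=(1-e^{a_j}w_j)(1-e^{a_j}w_j^{-1}),
\]
and $k_j$ does not depend on $w_j$. A pair in $V$ gives one factor, with $(a,b)=(t/2,z)$. A pair in $\g$ gives two, with $(a,b)=(t',z)$ and $(z,-z)$.

We make a Mayer expansion, writing $\prod_j\phi_j=\sum_{K\subset J}\prod_{j\in K}k_j/D_j$. The \emph{connected part} of the integral is the sum over those $K$ whose characters span $\mathfrak{t}^\vee$. For $I_d$ we require instead that they span the annihilator of the scalars.

In standard coordinates the characters are $\pm u_i\pm u_k$, $\pm u_i$ and $\pm2u_i$. So the torus annihilated by $K$ is $(\C^\times)^m$, acting by scalars on $m$ hyperbolic blocks $H(d^1),\dots,H(d^m)$ and trivially on a remaining block $e$. The sum over all $K$ with this annihilator is the product of the connected parts for the blocks. The hyperbolic block $H(d^j)$ gives the connected part of $I_{d^j}$. In the second case its parameters are doubled, because $g$ exchanges the two halves of the block. Comparing Weyl groups, an ordered tuple $d^\bullet$ has weight $1/(2^mm!)$. The same expansion shows that $\sum_dI_dx^d$ is the exponential of its connected parts. Hence the two quotients in the statement are the connected parts of $I^{\pm}_d$ and $I^\sigma_d$.

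Next we write the connected part as a Jeffrey-Kirwan residue. Let $\mathcal{Y}$ be the toric Deligne-Mumford quotient of $\C^{2J}$ by $T$ for a generic character, the coordinates having weights $e^{a_j}w_j^{\pm1}$. Let $\mathcal{Y}_K$ be the substack on which the coordinates outside $K$ vanish; its Koszul class is $\prod_{j\notin K}D_j$. If $K$ does not span, $\mathcal{Y}_K$ is empty. If $K$ spans, the coarse space of $\mathcal{Y}_K$ is toric, proper and birational over the affine quotient, so $\chi(\cO_{\mathcal{Y}_K})=\int\prod_{j\in K}D_j^{-1}$. Up to the constant factors, the connected part is therefore $\chi(\mathcal{Y},\prod_j(D_j+k_j))$.

Apply the equivariant Kawasaki-Riemann-Roch formula. It is a sum over the points $g\in g_0T$ for which $J_g=\{j\mid w_j(g)=1\}$ spans. Writing $w_j=w_j(g)e^{u_j}$, the term of $g$ is
\[
\int_{\mathcal{Y}_{J_g}}\prod_{j\in J_g}(a_j^2-u_j^2)\prod_{j\in J}\phi_j.
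\]
Suppose that $g$ in the first case, or $g^2$ in the second, has an eigenvalue $\lambda\neq\pm1$ on $E_d$. Scaling the eigenspaces of $\lambda$ and $\lambda^{-1}$ oppositely gives a cocharacter annihilated by $J_g$. So only $g^2=1$, respectively $g^4=1$, occur. If $w_j(g)=\varepsilon$, Taylor expansion gives
\[
\phi_j=\phi_j^0\cdot\big(1+2c_\varepsilon b_j(b_j+2a_j)+\text{terms of degree}\geq3\big),
\]
where $\phi_j^0=((a_j+b_j)^2-u_j^2)/(a_j^2-u_j^2)$ if $\varepsilon=1$ and $\phi_j^0=1$ otherwise. The factors from constant eigenvalues obey the same rule, with $c_\varepsilon b(b+2a)$ for each eigenvalue. These corrections do not involve the $u_j$, and they add up to $c(g)$.

Now $T$ is a maximal torus of $G^g$. After collecting conjugate points, the leading term is $\zeta(G^g,V^g)$, where
\[
\zeta(G,V)=\frac{(1+2z/t)^{\dim V^T}}{\#(N_G(T)/T)}\Big(-\frac{z+t'}{zt'}\Big)^{\dim T}\int_{\mathcal{Y}}\prod_j\big((a_j+b_j)^2-u_j^2\big)
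\]
and $\mathcal{Y}$ is formed from the non-zero weights of $V$ and $\g$. The last integral is a combination of the equivariant volumes of the $\mathcal{Y}_K$, which do not depend on the generic character. Hence $\zeta$ is well defined and multiplicative.
\end{proof}

\subsection{The local identity}

Define numbers $n_d^{\pm}$ by $\sum_dn^{\pm}_dx^d=(\sum_d\nu^{\pm}(E_d)x^d)^{1/2}$, and put
\begin{equation}\label{eq:kappa}
\kappa(v_1,v_2)=\tfrac1{12}\big((v_1+v_2)^2+4\,v_1\cdot v_2+\ell(v_1)-\ell(v_2)\big).
\end{equation}
All dimension vectors in the next statement are $\sigma$-invariant.

\begin{Thm}\label{thm:local}
There are polynomials $\beta_d$ and $\psi_d$ such that
\[
\chi_y(\cB_d;\sigma)=\beta_d(z/t)+z(z+t)\,\psi_d(z/t)+\text{terms of degree}\geq3.
\]
If $\epsilon^2=0$, then
\begin{multline*}
\sum_{d_1,d_2}(-1)^{v(d_1+d_2)^2/2}\big(1+\epsilon\kappa(v(d_1),v(d_2))\big)\,n^+_{d_1}n^-_{d_2}\,x^{d_1+d_2}\\
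=\exp\sum_{k\ \mathrm{odd}}\sum_{d\neq0}\frac{(-1)^{v(d)^2/2}}{2k}\Big(\beta_d(0)+\epsilon k^2\big(\psi_d(0)-\tfrac14\beta_d(0)\big)\Big)x^{kd}.
\end{multline*}
\end{Thm}

\begin{proof}
Put $\zeta^{\pm}=\sum_d\zeta(G^{\pm}_d,V^{\pm}_d)x^d$. An involution in $G_d^{\pm}$ splits $E_d$ into two self-dual objects of the same type. So the first quotient in Lemma \ref{lem:saddle} has term of degree zero $(\zeta^{\pm})^2$. By Lemmas \ref{lem:divide} and \ref{lem:weyl}, its coefficients are also equal to
\[
\sideset{}{'}\sum\chi_y(\cI^{\pm}_{d^\bullet;e};w)\frac{\det(1-e^{z+t'}w)}{\det(1-e^zw)\det(1-e^{t'}w)}.
\]
The terms of each degree of this expression have no pole along $z+t+t'=0$. From now on we restrict to this plane. Lemma \ref{lem:spec} then replaces $\cI$ by $\cB$, so the coefficients of $\zeta^{\pm}$ are polynomials in $z/t$. At $z=0$ the expression is the constant \eqref{eq:nu}, by \eqref{eq:stalk}. Thus
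\begin{equation}\label{eq:zeta}
\zeta^{\pm}|_{z=0}=\sum_dn^{\pm}_dx^d.
\end{equation}

An element $g\in G_d^\sigma$ with $g^4=1$ splits $E_d$ into an orthogonal object of class $v_1$ and a symplectic object of class $v_2$. The integer $\dim V_\varepsilon-2\dim\g_\varepsilon$ is $\mathrm{vd}^+(v_1)+\mathrm{vd}^-(v_2)$ for $\varepsilon=1$ and $\mathrm{vd}^-(v_1)+\mathrm{vd}^+(v_2)$ for $\varepsilon=-1$. It is $v_1\cdot v_2$ for each of $\varepsilon=\pm\sqrt{-1}$. By \eqref{eq:vd}, $c(g)=z(z+t)\kappa(v_1,v_2)$. Modulo degree three, the second quotient in Lemma \ref{lem:saddle} is therefore
\begin{equation}\label{eq:saddles}
\sum_{d_1,d_2}\big(1+z(z+t)\kappa(v(d_1),v(d_2))\big)\zeta^+_{d_1}\zeta^-_{d_2}\,x^{d_1+d_2}.
\end{equation}

We compute this quotient again from \eqref{eq:pbw}. That isomorphism is given by the Hall product, which on perverse cohomology is commutative up to the sign $(-1)^{v(d)\cdot v(d')}$ \cite{DM}. Duality reverses exact sequences, so $\sigma$ reverses Hall products. Hence $(-1)^{v(d)^2/2}\sigma$ acts multiplicatively on the symmetric algebra. Also $\sigma$ acts by $-1$ on the factor $\C$ and on $H^2(B\C^\times)$.

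The trace of an operator on a symmetric algebra is the exponential of $\sum_k\frac1k$ times the trace of its $k$th power on the generators. The even $k$ give $I^{\mathrm{hyp}}(2z,2t,2t')^{1/2}$, and adding a hyperbolic dimension vector does not change the sign $(-1)^{v(d)^2/2}$. So, after inserting this sign and using Lemma \ref{lem:spec}, the second quotient is
\[
\exp\sum_{k\ \mathrm{odd}}\sum_{d\neq0}\frac{(-1)^{v(d)^2/2}}{k}\left[\chi_y(\cB_d;\sigma)\frac{1+e^{-t}}{(1+e^z)(1+e^{-z-t})}\right]_{(z,t)\mapsto(kz,kt)}x^{kd}.
\]
The fraction is $\frac12(1-\frac14z(z+t)+\cdots)$. Compare with \eqref{eq:saddles} and take logarithms. Induction on $d$ gives the form of $\chi_y(\cB_d;\sigma)$. Writing $\epsilon$ for $z(z+t)$, setting $z/t=0$ and using \eqref{eq:zeta} gives the identity.
\end{proof}

\begin{Rem}
If $G_d^{\pm}$ is finite, \eqref{eq:zeta} gives $n_d^{\pm}=1/\#G_d^{\pm}$. So a coefficient of $Z^{\pm}$ is the orbifold Euler characteristic of the locus of objects which are $\sigma$-stable in the sense of \cite{Y1}, corrected by the strictly semistable strata.
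\end{Rem}

\section{Orientifold Donaldson-Thomas theory of a K3 surface}

We now combine the two previous sections with the trace of the duality on BPS cohomology, and solve the resulting equations.

\subsection{Reduction to an elliptic surface}

\begin{Lem}\label{lem:indep}
The series $\DT^{\pm}$ do not depend on $(X,\omega)$.
\end{Lem}

\begin{proof}
By Riemann-Roch, the local model at $E_d$ is determined by $d$, the classes of the $E_i$, the involution of $Q_0$ and the types of the self-dual $E_i$. So $\nu^{\pm}$ is constant on configuration spaces of simple objects. By Proposition \ref{prop:nu}, the coefficients of $\DT^{\pm}$ are then universal polynomials in $\chi(X)$ and the Euler characteristics of the spaces of all, of orthogonal, and of symplectic stable bundles with $c_1=0$.

These spaces are homeomorphic to moduli spaces of irreducible anti-self-dual connections for the Ricci-flat metric \cite[Chapter 6]{DK}. So they are constant along a twistor line. By the assumption on $\omega$, the twistor line of $(X,\omega)$ contains a surface with trivial Picard group, on which stability does not depend on the K\"ahler class. Any two such surfaces are joined by a chain of twistor lines meeting at such surfaces \cite{Ve}.
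\end{proof}

From now on $X$ is an elliptic K3 surface whose Picard group is generated by a section $C_0$ and a fibre $C_1$. Each coefficient of $\DT^{\pm}$ involves finitely many classes $v$, and we take $\omega$ close enough to $C_1$ to be suitable for all of them \cite[\S5.3]{HL}. Let $\Phi$ be the relative Fourier-Mukai transform. Normalize it so that $\Phi(\cO_X)=\cO_{C_0}(-1)$ and the objects $L_x=\Phi(\cO_x[-1])$ are the rank one torsion-free sheaves of degree zero on fibres. The next statement is a form of the spectral cover construction \cite{FMW}.

\begin{Lem}\label{lem:FM}
The functor $\Phi$ identifies $\MM_{(r,s)}$ with the stack of semistable one dimensional sheaves of class $\beta=rC_0+(r+s)C_1$ and Euler characteristic zero. In particular $M_v$ is projective.
\end{Lem}

\begin{proof}
It suffices to match the simple objects. We use three facts. A torsion-free sheaf which is semistable of degree zero on the generic fibre is sent to a pure one dimensional sheaf. If its first Chern class is $aC_1$, the image has $\chi=a$. Finally, if $\Hom(L_x,F)=\Hom(F,L_x)=0$ for all $x$, then $\Phi^{-1}(F)$ is locally free.

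Let $E$ be a stable bundle with $c_1=0$. Then $\Hom(L_x,\Phi(E))=\Ext^1(\cO_x,E)=0$. A stable proper subsheaf of $\Phi(E)$ with $\chi\geq0$ would therefore come from a bundle of non-negative degree mapping injectively to $E$ and different from it. This is impossible, so $\Phi(E)$ is stable.

Conversely, let $F$ be stable with $\chi(F)=0$ and not of the form $L_x$. Then $E=\Phi^{-1}(F)$ is a bundle, semistable on the generic fibre. If it is not stable, suitability gives a saturated proper subsheaf with $c_1=aC_1$ and $a\geq0$. The transform of this subsheaf destabilizes $F$.
\end{proof}

\subsection{The trace of the duality}

Define $b(n;y)$ by
\[
\sum_nb(n;y)q^n=q^{-1}\prod_{m\geq1}(1+q^m)^{-20}(1+yq^m)^{-2}(1+y^{-1}q^m)^{-2}.
\]

\begin{Prop}\label{prop:trace}
For all $v=(r,s)\neq0$ we have $\chi_y(\cB_v;\sigma)=-(-1)^{rs}\,b(rs;y)$.
\end{Prop}

\begin{proof}
We use the following results of \cite[Theorems 1.2, 1.5 and 1.6]{DHKSV} on sheaves of Mukai vector $(0,\beta,\chi)$, where $\beta$ is effective.
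\begin{enumerate}
\item In the Borel-Moore homology of the semistable stack, the module generated from the reduced virtual class by tautological classes is $H^*(\cB)\otimes H^*(B\C^\times)$.
\item The corresponding module for the stack of all sheaves restricts isomorphically onto it.
\item The Betti numbers of $\cB$ do not depend on $\chi$. They are those of the Hilbert scheme $X^{[n]}$, $n=\beta^2/2+1$, and they vanish if $n<0$.
\end{enumerate}
By Lemma \ref{lem:FM} these apply to $\MM_v$, with $n=rs+1$. We may assume that $n\geq0$.

Let $\mathbb{D}$ be the free algebra on the descendents $\tau_k(\gamma)$, $k\geq1$, where $\gamma\in H^*(X,\C)$ and $\tau_k(\gamma)$ is the part of degree $2k$ of the Mukai pairing of $\gamma$ with the universal object. The scalar automorphisms define a locally nilpotent derivation of $\mathbb{D}$ which preserves the annihilator of the reduced class. Let $\mathbb{D}^0$ be its kernel. The module in (1) is then $R[u]$, where $R$ is a quotient of $\mathbb{D}^0$ of the same dimension as $H^*(X^{[n]})$. The involution fixes the reduced class and acts by
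\begin{equation}\label{eq:desc}
\sigma(\tau_k(\gamma))=(-1)^k\tau_k(\gamma^\vee),
\end{equation}
where $\vee$ is $-1$ on $H^2(X)$ and $+1$ on $H^0(X)\oplus H^4(X)$. We may choose $u$ with $\sigma(u)=-u$. It remains to identify the ring $R$.

Tensoring by a line bundle, we may assume that $\chi$ is large. Choose a K3 surface $X'$ with a class $\beta'$ of square $\beta^2$, all of whose curves are integral, and a complex isometry $H^2(X)\simeq H^2(X')$ taking $\beta$ to $\beta'$. This identifies the two descendent algebras. Let $M'$ be the smooth moduli space for $(0,\beta',\chi)$.

By \cite[Theorem 2.1]{KT}, reduced integrals over the space of stable pairs on $X$ of class $(\beta,\chi)$ are integrals over $X^{[l]}\times\mathbb{P}^{n}$, $l=\chi+n-1$, against the Euler class of $\cO(\beta)^{[l]}(1)$. The universal sheaf has class $[\cO]-[I_Z^\vee(-C)]$, where $Z$ and $C$ are the universal subscheme and curve. So by \cite{EGL} its descendent integrals depend only on intersection numbers, and they agree for $X$ and $X'$. This way of removing the divisibility of $\beta$ is due to Kool and Thomas.

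Suppose that $\tau\in\mathbb{D}^0$ vanishes in $R$. By (2) it kills the reduced class of the stack of all sheaves. Pull this back along the quasi-smooth map from the space of pairs. We find that all pair integrals containing $\tau$ vanish, on $X$ and hence on $X'$. On $X'$ the space of pairs is a projective bundle over $M'$, and $\mathbb{D}^0$ surjects onto $H^*(M')$ \cite{Ma}. By Poincar\'e duality $\tau$ vanishes in $H^*(M')$. Thus $R$ surjects onto $H^*(M')$, and by (3) the two are isomorphic.

If $n\geq2$, complex isometries of Mukai lattices induce isomorphisms of the cohomology rings of smooth moduli spaces which respect descendents; this theorem of Markman is stated in \cite[Theorem 2.4]{Ob}. Use the isometry which is the identity on $H^2(X)$ and takes $(r,0,-s)$ to $(1,0,-rs)$. It gives $R\simeq H^*(X^{[n]})$, compatibly with the Hodge filtration and with \eqref{eq:desc}. On a Nakajima monomial with parts $m_1,\dots,m_k$, the involution \eqref{eq:desc} acts by $\prod_i(-1)^{m_i-1}=(-1)^{n+k}$. Summing over the monomials gives the formula. If $n=1$, then $M'$ is a K3 surface with $H^2(M')\simeq v^\perp/v$, and \eqref{eq:desc} acts trivially; the trace is $20+2y+2y^{-1}$. If $n=0$ the trace is $1$.
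\end{proof}

\subsection{Bilinear relations}

Put $\partial=p\partial_p$ and $\partial'=q\partial_q$, and write $(F,G)=\partial F\,\partial'G+\partial'F\,\partial G$. Let $F^\natural$ be obtained from $F$ by multiplying the coefficient of $p^rq^s$ by $(-1)^{rs}$. Put $\rho=\log(p^2q)$. Define $\Psi$ and $\Gamma$ by
\begin{equation}\label{eq:Psi}
\exp\Big(-\sum_{k\ \mathrm{odd}}\sum_{v\neq0}\frac{b(rs;e^{kz})}{2k\cosh^2(kz/2)}x^{kv}\Big)=\Psi\cdot\Big(1+\frac{z^2}{12}\Gamma+\cdots\Big),
\end{equation}
where $v=(r,s)$ runs over $r\geq0$, $r+s\geq0$.

\begin{Thm}\label{thm:bilinear}
The Vafa-Witten series satisfy
\begin{gather}
Z^+Z^-=\Psi^\natural,\label{eq:first}\\
2\partial\partial'(Z^+Z^-)+4(Z^+,Z^-)+Z^-(\rho,Z^+)-Z^+(\rho,Z^-)=(\Gamma\Psi)^\natural.\label{eq:second}
\end{gather}
\end{Thm}

\begin{proof}
The sheaf $\cB_v$ is admissible. Indeed it is a summand of a shift and twist of $\pi_!\Q$. By Lemma \ref{lem:model} and its non-equivariant version, the stack is locally a product along each leaf. So the weight graded cohomology sheaves of $\pi_!\Q$ are locally constant polarizable variations with a lattice, and these have finite monodromy.

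By Lemmas \ref{lem:model} and \ref{lem:FM} and Theorem \ref{thm:local}, we may therefore apply Theorem \ref{thm:salamon}. The coefficient of $z^2$ in $\chi_y(\cB_v;\sigma)$ is the Euler integral of $E_d\mapsto\psi_d(0)$. Its constant term is the Euler integral of $E_d\mapsto\beta_d(0)$, by \eqref{eq:stalk} and the Lefschetz formula.

Constructible functions on the monoid $M^\sigma$ form a ring under convolution, and Euler integration is a homomorphism from it to $\Q[\![p/q,q]\!]$. The identity of Theorem \ref{thm:local}, for all choices of the $E_i$, is an identity in this ring. By Proposition \ref{prop:nu}, the function $E_d\mapsto n^{\pm}_d$ integrates to $Z^{\pm}$. Integrating and using Proposition \ref{prop:trace}, we obtain
\[
\sum_{v_1,v_2}(1+\epsilon\kappa(v_1,v_2))Z^+_{v_1}Z^-_{v_2}x^{v_1+v_2}=\Big(\Psi+\frac{\epsilon}{12}\Gamma\Psi\Big)^\natural.
\]
By \eqref{eq:kappa} this is the pair of equations in the statement.
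\end{proof}

We now evaluate $\Psi$ and $\Gamma$, in the notation \eqref{eq:ei}. For $q=e^{\pi i\tau}$ the numbers $16e_1$, $16e_2$, $16e_3$ are the Weber functions $\mathfrak{f}_1^{24}$, $-\mathfrak{f}^{24}$, $\mathfrak{f}_2^{24}$ of $\tau$. They are the roots of $(T+16)^3=j(q^2)T$. Hence
\begin{equation}\label{eq:weber}
e_1+e_2+e_3=-3,\qquad e_1e_2e_3=-1,\qquad j(p^2)-j(q^2)=256\,\Pi^2/c.
\end{equation}
Put $\theta=\log(\eta(p^2)\eta(q^2))$ and
\begin{gather*}
C=e^{-6\theta}(j(p^2)-j(q^2))^{-1/4}=\frac{\cN^2c^{1/2}}{16\,p\,q^{1/2}},\\
\begin{aligned}
Y_1&=(h(q)-h(p))^{1/2},&Y_2&=(h(q)-h(-p))^{1/2},\\
Y_3&=(h(p)-h(-q))^{1/2},&Y_4&=(h(-p)-h(-q))^{1/2}.
\end{aligned}
\end{gather*}
Call a series \emph{even} if it involves only even powers of $p$ and of $q$, and write $\equiv$ for equality modulo even series.

\begin{Lem}\label{lem:Psi}
We have $\Psi=CY_1$ and $\Gamma\equiv6\,\partial\partial'Y_1/Y_1-24\,(\theta,\log Y_1)$.
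\end{Lem}

\begin{proof}
Put $b(n)=b(n;1)$ and $T=\sum_nb(n)q^n=1/h(q)$. Up to a constant, $T$ is the McKay-Thompson series of the class 2B. Divide the twisted denominator formula for this class by the square root of the untwisted one, taken at $(p^2,q^2)$ \cite[\S\S7--8]{Bo}. This gives
\[
\exp\Big(-\sum_{k\ \mathrm{odd}}\sum_{rs\neq0}\frac{b(rs)}{k}x^{kv}\Big)=\frac{T(p)-T(q)}{(j(p^2)-j(q^2))^{1/2}}.
\]
Since $b(0)=-24$, the classes with $rs=0$ contribute $h(p)h(q)e^{-12\theta}$. The product of the two expressions is $\Psi^2$, and it equals $C^2Y_1^2$.

Put $E(q)=E_2(q^2)=\sum_iE_iq^i$. The coefficient of $z^2$ in $\cosh^{-2}(z/2)\sum_nb(n;e^z)q^n$ is
\[
-T\Big(\frac14+2\sum_{m\geq1}\frac{q^m}{(1+q^m)^2}\Big)=\frac{T\,(E_2(q)-4E(q))}{12}=\frac{\partial'T-2ET}{12}.
\]
Writing $ET=\sum_nb'(n)q^n$, we get $\Gamma=\partial\partial'\log\Psi+G$ with $G=\sum_{k\ \mathrm{odd}}\sum_{v\neq0}k\,b'(rs)x^{kv}$. Let $\lambda=2\log Y_1$. We claim that
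\begin{equation}\label{eq:G}
G\equiv\partial\partial'\lambda-E(q)\partial\lambda-E(p)\partial'\lambda.
\end{equation}

Let $n$ be odd and, in this paragraph, let $q=e^{2\pi i\tau}$. By the first part, the coefficient of $p^n$ in $\lambda$ is $-T_n/n$, and that in $G$ is $G_n$, where
\[
T_n=\sum_{ad=n}\ \sum_{l\bmod d}T\Big(\frac{a\tau+l}{d}\Big),\qquad G_n=\sum_{ad=n}\ \sum_{l\bmod d}\frac ad\,(ET)\Big(\frac{a\tau+l}{d}\Big).
\]
So the coefficient of $p^n$ in \eqref{eq:G} asserts that
\[
G_n-ET_n=-\partial'T_n+\sum_{m\leq n,\ m\ \mathrm{odd}}\frac{E_{n-m}}{m}\,\partial'T_m.
\]
The left side is unchanged when $E$ is replaced by its non-holomorphic modular completion. So both sides are weakly holomorphic forms of weight two for $\Gamma_0(2)$. Both vanish at the cusp $0$, because $T$ does. Both have principal part $nq^{-n}-\sum_mE_{n-m}q^{-m}$ at $\infty$. A holomorphic form of weight two for $\Gamma_0(2)$ which vanishes at a cusp is zero, so the two sides agree.

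The difference of the two sides of \eqref{eq:G} is an even function of $p/q$ plus a power series symmetric in $p$ and $q$. We have shown that it has no odd powers of $p$, so it is even. This proves \eqref{eq:G}. Thus $\Gamma\equiv\frac32\partial\partial'\lambda-12(\theta,\lambda)$. Finally $\partial\partial'(Y_1^2)=0$ gives $\partial\partial'\lambda=4\,\partial\partial'Y_1/Y_1$.
\end{proof}

\subsection{The partition functions and \texorpdfstring{$S$}{S}-duality}

The solution of the bilinear relations rests on the following algebraic identity.

\begin{Lem}\label{lem:wave}
Let $f_m=(\Pi P_m/c)^{1/2}$ for $m=0,1,2,3$. Then $\partial\partial'f_m/f_m$ does not depend on $m$.
\end{Lem}

\begin{proof}
Let $(i,j,k)$ be a cyclic permutation of $(1,2,3)$. Put $U_i=W_jW_k$ and $D_i=2/e_i-c(c+3)$. From \eqref{eq:weber} we obtain $U_i^2=1-c(c+3)e_i-ce_i^2$ and
\begin{equation}\label{eq:PP}
P_0P_i=c\,(D_i+2U_i/e_i),\qquad P_jP_k=-c\,(D_i-2U_i/e_i).
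\end{equation}
The product of the two brackets is $\Delta^2=c(c+1)^2(c+4)$. Let $4\vartheta_i$ be the logarithm of their ratio. Then, up to constants,
\[
2\log f_m=L\pm\vartheta_1\pm\vartheta_2\pm\vartheta_3,\qquad L=\log\Pi+\tfrac12\log(\Delta/c),
\]
and the product of the three signs is $+1$. In $4\,\partial\partial'f_m/f_m$ the coefficient of the $i$th sign is
\begin{equation}\label{eq:coef}
2\partial\partial'\vartheta_i+\partial L\,\partial'\vartheta_i+\partial'L\,\partial\vartheta_i+(\vartheta_j,\vartheta_k).
\end{equation}
We show that this vanishes. By symmetry take $i=3$.

We may multiply $\partial$ by a function of $p$ and $\partial'$ by a function of $q$. So take $\partial=\partial/\partial c$ and, by \eqref{eq:weber}, $\partial'\log e_i=e_j-e_k$. Put $\mathsf{m}=c(c+1)(c+4)$ and $\mathsf{n}=2c^2+7c+2$. Using $\Pi^2=\prod_i(c-e_i)$, we compute
\begin{align*}
\partial\vartheta_i&=-\frac{\mathsf{n}+3ce_i}{2\mathsf{m}U_i},&\partial L&=\frac12\sum_i\frac1{c-e_i}+\frac{c^2+2c-2}{2\mathsf{m}},\\
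\partial'\vartheta_i&=-\frac{e_j-e_k}{2U_i},&\partial'L&=\frac{c\,(e_1-e_2)(e_2-e_3)(e_3-e_1)}{2\Pi^2}.
\end{align*}
Write $e=e_3$ and $R(c)=(c-e_1)(c-e_2)=c^2+(3+e)c-1/e$. After multiplication by $4\mathsf{m}U_3/(e_1-e_2)$, the expression \eqref{eq:coef} becomes
\[
\mathsf{m}\Big(\frac{2c+3+e}{R(c)}-\frac1{c-e}\Big)-(c^2+2c-2)+\frac{c(\mathsf{n}+3ce)R(e)}{R(c)(c-e)}+\frac{e(\mathsf{n}-9c-6ce)}{c-e}.
\]
Multiplying by $R(c)(c-e)/c$ gives
\[
(c^2+5c+4)(c^2-2ec-3e-e^2+1/e)+R(c)\big(-c^2+(3e-2)c+2-6e^2\big)+(\mathsf{n}+3ce)R(e).
\]
The coefficient of each power of $c$ is zero.
\end{proof}

\begin{Thm}\label{thm:main}
For every projective K3 surface $X$ and every $\omega$ as in Section \ref{sec:prelim}, we have $\DT^{\pm}=(Z^{\pm})^2$ where, in the notation \eqref{eq:ei},
\[
Z^+=\frac{\cN}{2}\left(\sqrt{P_0}+\sqrt{P_3}\right),\qquad\qquad Z^-=\frac{\cN}{64\,p\,q^{1/2}}\sqrt{P_1}.
\]
The terms with $P_0$ and $P_3$ are the contributions of even and odd rank, respectively.
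\end{Thm}

\begin{proof}
By Lemma \ref{lem:indep} we may use Theorem \ref{thm:bilinear}. Denote the two proposed series by $\hat Z^{\pm}$. By the parity conditions of Section \ref{sec:prelim}, $Z^+$ is invariant under $(p,q)\mapsto(-p,-q)$ and $Z^-$ under $p\mapsto-p$. The same holds for $\hat Z^{\pm}$.

We first check \eqref{eq:first} for $\hat Z^{\pm}$. The relations \eqref{eq:weber} in the variable $p$ give $16(h(p)+h(-p))=c(c+3)$ and $256h(p)h(-p)=-c$. So \eqref{eq:PP} becomes
\[
P_0P_1=16c\,(Y_1+Y_2)^2,\qquad P_3P_1=16c\,(Y_3-Y_4)^2.
\]
By Lemma \ref{lem:Psi},
\[
\hat Z^+\hat Z^-=\tfrac12C(Y_1+Y_2+Y_3-Y_4)=\Psi^\natural.
\]
Hence $Z^{\pm}=e^{\pm\phi}\hat Z^{\pm}$ for a series $\phi$ without constant term. It is invariant under both sign changes, so it is even. We must show that $\phi=0$.

Put $l^{\pm}=\log Z^{\pm}$, $\gamma=\log C$ and $Y=Z^+Z^-/C$. The operation $\natural$ commutes with $\partial$, with $\partial'$ and with multiplication by even series. Dividing \eqref{eq:second} by $Z^+Z^-$ and using Lemma \ref{lem:Psi} therefore gives
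\[
4(l^+,l^-)+(\rho,l^+-l^-)\equiv4\,\frac{\partial\partial'Y}{Y}-(2\gamma+24\theta,\log Y).
\]
Substitute $\log Y=l^++l^--\gamma$. The terms $(l^+,l^-)$ cancel, leaving
\[
\sum_{\pm}\Big(4\,\frac{\partial\partial'Z^{\pm}}{Z^{\pm}}-(6\gamma+24\theta\pm\rho,\,l^{\pm})\Big)\equiv0.
\]
Each summand is invariant under one of the two sign changes and their sum is even, so each is even. Equivalently, $\partial\partial'F^{\pm}/F^{\pm}$ is even, where
\[
F^{\pm}=Z^{\pm}\exp\big(-\tfrac14(6\gamma+24\theta\pm\rho)\big).
\]
Up to a constant, the exponential is $\cN^{-1}(\Pi/c)^{1/2}(p^2q)^{(1\mp1)/4}$. So the corresponding functions $\hat F^+$ and $\hat F^-$ are constant multiples of $f_0+f_3$ and $f_1$. By Lemma \ref{lem:wave}, $\partial\partial'\hat F^{\pm}/\hat F^{\pm}=\partial\partial'f_0/f_0$, which is also even.

Since $F^{\pm}=e^{\pm\phi}\hat F^{\pm}$, it follows that $(\phi,\log\hat Z^{\pm})$ is even. Thus $\phi$ pairs to zero with the non-even parts of $\log\hat Z^+$ and $\log\hat Z^-$. In the variables $p/q$ and $q$, their terms of lowest degree are $\frac12p/q$ and $12q$. If $x^v$ is a monomial of lowest degree in $\phi$, then $v$ is orthogonal to both $(1,-1)$ and $(0,1)$, so $v=0$. Hence $\phi=0$.
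\end{proof}

The instanton number is $c_2/2$ for an orthogonal bundle and $c_2$ for a symplectic bundle. We therefore define the partition functions by
\[
Z_{O(r)}(\tau)=q^{-1/4}[p^r]Z^+\big|_{q=e^{\pi i\tau}},\qquad Z_{Sp(r)}(\tau)=q^{1/4}[p^r]Z^-\big|_{q=e^{2\pi i\tau}}.
\]
As $X$ is simply connected, every orthogonal bundle is orientable. So $Z_{O(r)}$ is the partition function of $SO(r)$, summed over all values of $w_2$, with the two orientations identified.

\begin{Thm}\label{thm:S}
The partition functions are holomorphic on the upper half plane. For all $n\geq0$,
\begin{align*}
Z_{O(2n)}(-1/\tau)&=(\tau/i)^{-3/2}\,Z_{O(2n)}(\tau),\\
Z_{O(2n+1)}(-1/2\tau)&=32\,(2\tau/i)^{-3/2}\,Z_{Sp(2n)}(\tau).
\end{align*}
\end{Thm}

\begin{proof}
Let $q=e^{\pi i\tau}$ and $K=\eta(q^2)^{-3}(p^4)_\infty^{-3}\Pi^{-1/4}$. Theorem \ref{thm:main} says that
\begin{gather*}
\sum_nZ_{O(2n)}(\tau)p^{2n}=\tfrac12K\sqrt{P_0},\qquad\sum_nZ_{O(2n+1)}(\tau)p^{2n+1}=\tfrac12K\sqrt{P_3},\\
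\sum_nZ_{Sp(2n)}(\tau/2)p^{2n+1}=\tfrac1{64}K\sqrt{P_1}.
\end{gather*}
We have $P_i=(c/e_i)(1+O(c))$. So each coefficient is $\eta(q^2)^{-3}$ times a Laurent polynomial in the $e_i$, times $1$, $\mathfrak{f}_2^{-12}$ or $\mathfrak{f}_1^{-12}$, respectively. The transformation $\tau\mapsto-1/\tau$ fixes $\mathfrak{f}$, exchanges $\mathfrak{f}_1$ and $\mathfrak{f}_2$, and multiplies $\eta(q^2)$ by $(\tau/i)^{1/2}$.
\end{proof}

\begin{Ex}
Let $q\to0$ with $x=p/q$ fixed. This keeps only the sums of copies of $\cO_X$, whose Ext quiver has one node and no arrows. Then $W_1=W_2=1$ and $W_3=(1-x^2)^{1/2}$, so
\[
\DT^+=(1+x)(1-x^2)^{-1/4},\qquad\DT^-=(1-x^2)^{-1/4}.
\]
As in the rigid examples of \cite[\S3.4]{Y1}, the orthogonal series has one term for each parity of the rank, while the symplectic series has only one.
\end{Ex}

\begin{Ex}
The isomorphisms of low rank give checks which were not used in the proof. Let $Q=e^{2\pi i\tau}$ and $G(Q)=\eta(Q)^{-24}$. For $w\in H^2(X,\Z_2)$, the $SU(2)$ series of \cite[\S4.1]{VW} is
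\[
Z_w=\tfrac14\delta_{w,0}\,G(Q^2)+\tfrac12\big(G(Q^{1/2})+(-1)^{w^2/2}G(-Q^{1/2})\big).
\]
For $Sp(2)=SU(2)$, Theorem \ref{thm:main} gives
\[
\frac{Z_{Sp(2)}}{Z_{Sp(0)}}=\frac{1}{8h(Q)^2}+12+1024\,h(Q)=\frac{G(Q^2)}{2\,G(Q)^2}\,Z_0,
\]
the Vafa-Witten series times an eta quotient. For $SO(4)=(SU(2)\times SU(2))/\Z_2$ it gives
\[
\frac{Z_{O(4)}}{Z_{O(0)}}=\frac{(j(Q)-768)^2}{64}-6141=\frac{1}{4\,G(Q)^2}\sum_{w}Z_w^2,
\]
where the sum is over all $2^{22}$ classes $w$.
\end{Ex}

\begin{Rems}
\begin{enumerate}
\item The weight $-3/2$ is carried by the objects of rank zero, since $Z_{O(0)}=\eta(e^{2\pi i\tau})^{-3}$. It reflects the compactification by self-dual complexes, just as the weight $-12$ in type $A$ reflects the compactification by torsion-free sheaves.
\item The method uses only the second order expansion at $y=1$. It does not determine the refined series $A^{\pm}$, nor the separate contributions of the values of $w_2$.
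\end{enumerate}
\end{Rems}

\footnotesize
\begin{thebibliography}{99}

\bibitem{AHR} J. Alper, J. Hall and D. Rydh, A Luna \'etale slice theorem for algebraic stacks, \emph{Ann. of Math.} 191 (2020).

\bibitem{AHH} J. Alper, D. Halpern-Leistner and J. Heinloth, Existence of moduli spaces for algebraic stacks, \emph{Invent. Math.} 234 (2023).

\bibitem{Bo} R. Borcherds, Monstrous moonshine and monstrous Lie superalgebras, \emph{Invent. Math.} 109 (1992).

\bibitem{Br} T. Bridgeland, Stability conditions on K3 surfaces, \emph{Duke Math. J.} 141 (2008).

\bibitem{Bu} C. Bu, Orthosymplectic Donaldson-Thomas theory, arXiv:2503.20667.

\bibitem{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u{a}durariu, Cohomology of symmetric stacks, arXiv:2502.04253.

\bibitem{CMSS} S. Cappell, L. Maxim, J. Sch\"urmann and J. Shaneson, Equivariant characteristic classes of singular complex algebraic varieties, \emph{Comm. Pure Appl. Math.} 65 (2012).

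\bibitem{Da} B. Davison, Purity and 2-Calabi-Yau categories, \emph{Invent. Math.} 238 (2024).

\bibitem{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann and E. Vasserot, Hecke operators on symplectic surfaces and $\chi$-independence, arXiv:2607.01355.

\bibitem{DM} B. Davison and S. Meinhardt, Cohomological Donaldson-Thomas theory of a quiver with potential and quantum enveloping algebras, \emph{Invent. Math.} 221 (2020).

\bibitem{DMu} B. Dirks and M. Musta\c{t}\u{a}, The Hilbert series of Hodge ideals of hyperplane arrangements, arXiv:2003.11681.

\bibitem{DK} S. Donaldson and P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{ER} D. Edidin and D. Rydh, Canonical reduction of stabilizers for Artin stacks with good moduli spaces, \emph{Duke Math. J.} 170 (2021).

\bibitem{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, On the cobordism class of the Hilbert scheme of a surface, \emph{J. Algebraic Geom.} 10 (2001).

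\bibitem{FMW} R. Friedman, J. Morgan and E. Witten, Vector bundles over elliptic fibrations, \emph{J. Algebraic Geom.} 8 (1999).

\bibitem{HK} L. Hennecart and T. Kinjo, The BPS decomposition theorem, arXiv:2509.21298.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{HLY} C. Hwang, S. Lee and P. Yi, Holonomy saddles and supersymmetry, \emph{Phys. Rev. D} 97 (2018).

\bibitem{JK} Y. Jiang and M. Kool, Twisted sheaves and $SU(r)/\Z_r$ Vafa-Witten theory, \emph{Math. Ann.} 382 (2022).

\bibitem{JT} Y. Jiang and H.-H. Tseng, A proof of all ranks S-duality conjecture for K3 surfaces, arXiv:2003.09562.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Ki} F. Kirwan, Partial desingularisations of quotients of nonsingular varieties and their Betti numbers, \emph{Ann. of Math.} 122 (1985).

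\bibitem{KT} M. Kool and R. Thomas, Reduced classes and curve counting on surfaces II: calculations, \emph{Algebr. Geom.} 1 (2014).

\bibitem{LW} A. Libgober and J. Wood, Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types, \emph{J. Differential Geom.} 32 (1990).

\bibitem{Ma} E. Markman, Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces, \emph{J. Reine Angew. Math.} 544 (2002).

\bibitem{MT} D. Maulik and R. Thomas, Sheaf counting on local K3 surfaces, \emph{Pure Appl. Math. Q.} 14 (2018).

\bibitem{MSS} L. Maxim, M. Saito and J. Sch\"urmann, Hirzebruch-Milnor classes of complete intersections, \emph{Adv. Math.} 241 (2013).

\bibitem{Ob} G. Oberdieck, Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces, \emph{SIGMA} 18 (2022), 076.

\bibitem{Sa} S. Salamon, On the cohomology of K\"ahler and hyper-K\"ahler manifolds, \emph{Topology} 35 (1996).

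\bibitem{Ta} T. Tajakka, Uhlenbeck compactification as a Bridgeland moduli space, \emph{Int. Math. Res. Not.} (2023).

\bibitem{TT} Y. Tanaka and R. Thomas, Vafa-Witten invariants for projective surfaces II: semistable case, \emph{Pure Appl. Math. Q.} 13 (2017).

\bibitem{Te} C. Teleman, The quantization conjecture revisited, \emph{Ann. of Math.} 152 (2000).

\bibitem{Va} C. Vafa, Geometric origin of Montonen-Olive duality, \emph{Adv. Theor. Math. Phys.} 1 (1997).

\bibitem{VW} C. Vafa and E. Witten, A strong coupling test of $S$-duality, \emph{Nuclear Phys. B} 431 (1994).

\bibitem{Ve} M. Verbitsky, Cohomology of compact hyperk\"ahler manifolds and its applications, \emph{Geom. Funct. Anal.} 6 (1996).

\bibitem{Wu} S. Wu, $S$-duality in Vafa-Witten theory for non-simply laced gauge groups, \emph{J. High Energy Phys.} (2008).

\bibitem{Y1} M. B. Young, Self-dual quiver moduli and orientifold Donaldson-Thomas invariants, \emph{Commun. Number Theory Phys.} 9 (2015), arXiv:1408.4888.

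\bibitem{Y2} M. B. Young, Representations of cohomological Hall algebras and Donaldson-Thomas theory with classical structure groups, \emph{Comm. Math. Phys.} 380 (2020).

\end{thebibliography}

\end{document}
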